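\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tm}{\mathsf{t}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Life span of the mean field approximation]{The Life Span of The Mean Field Approximation for Weakly Interacting Bosons on a Circle}
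\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Bosons on a circle with a repulsive contact interaction of strength $1/N$, starting from an arbitrary condensate of finite energy. Unless the condensate is a plane wave, we prove that the cubic Schr\"odinger equation describes the reduced density matrices on $|t|\leqslant T_N$ if and only if $T_N=o(\sqrt N)$. We also determine what happens afterwards. At times of order $\sqrt N$, the angle variables of the condensate acquire Gaussian random shifts. At most later times, the gas is uniformly distributed over the invariant torus of the initial datum. The time uniform estimates of X. Chen and of later authors rest on dispersion, and for a confined, moving condensate the known estimates stop at times of order $\log N$. Our proof uses a Bohr-Sommerfeld rule for the Bethe quantum numbers and the strict concavity of the energy in the actions, which we establish for data of any size.
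\end{abstract}

\maketitle

\section{Introduction}

A Bose-Einstein condensate is a state of a gas in which almost all particles share one wave function. In the laboratory, such a gas is held in a trap and observed over many periods of its collective oscillations. The basic microscopic model of a confined gas in one dimension is that of Lieb and Liniger \cite{LL}. On $\T=\R/2\pi\Z$, with weak coupling and a condensed initial state, it reads
\begin{equation}\label{eq:Nbody}
i\partial_t\Psi_N(t)=H_N\Psi_N(t),\quad H_N=-\sum_{j=1}^N\partial_{x_j}^2+\frac{2g}{N}\sum_{i<j}\delta(x_i-x_j),\quad \Psi_N(0)=\phi_0^{\otimes N}.
\end{equation}
Throughout, $g>0$, $\phi_0\in H^1(\T)$ and $\|\phi_0\|_{L^2}=1$. The mean field approximation replaces the $\ell$-particle density matrix $\gamma_N^{(\ell)}(t)$ of $\Psi_N(t)$, normalized to have trace one, by $|\phi(t)\ra\la\phi(t)|^{\otimes\ell}$, where
\begin{equation}\label{eq:NLS}
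i\partial_t\phi=-\partial_x^2\phi+2g|\phi|^2\phi,\qquad \phi(0)=\phi_0 .
\end{equation}
The energy of this equation is $\cE(u)=\int(|u'|^2+g|u|^4)dx$.

For fixed $t$, approximations of this kind are well understood. See \cite{Hepp,RS,KP,CLS} for Hartree equations and \cite{AGT,AB,Ros} for the cubic equation in one dimension. The general error bounds grow at least exponentially in $t$, so they carry information for $t\lesssim\log N$ at best. Grillakis, Machedon and Margetis \cite{GMM1,GMM2} introduced a second order correction whose error grows slowly. X. Chen \cite{Chen} adapted it to 3-body interactions in $\R^3$ and obtained an error bound which is uniform in time. Further long time results are in \cite{KP,Lee,DL,NRS}. In all of them the condensate disperses.

\begin{remark}
For a confined gas, Benedikter, Boccato and Morellini \cite{BBM} recently reached times $o(\sqrt N)$ when the condensate is stationary. We know of no result for a continuum gas which goes beyond logarithmic times for general moving, confined condensates. The physics literature expects collective oscillations to collapse by quantum dephasing \cite{Pit}.
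\end{remark}

The purpose of this paper is to settle the question for equation \ref{eq:Nbody}, with no restriction on $g>0$ or on the size of $\phi_0$.

\subsection{Spectral Representation of The Problem}

We recall the classical spectral theory from \cite{GK,Kor}, rescaled to our normalization. For $u\in H^1(\T)$, let $\Delta(\lambda;u)$ be the trace of the monodromy matrix over $[0,2\pi]$ of
\[
y'=\begin{pmatrix}-i\lambda/2&-i\sqrt g\,\bar u\\ i\sqrt g\,u& i\lambda/2\end{pmatrix}y .
\]

(Z1) $\Delta$ is entire and real on $\R$, and $\Delta=2\cos\pi\lambda+o(1)$ at infinity in horizontal strips. The set of real $\lambda$ with $|\Delta|\geqslant2$ is a union of disjoint, increasingly ordered intervals $G_m=[\lambda_m^-,\lambda_m^+]$, $m\in\Z$, called gaps, with $\lambda_m^\pm=m+o(1)$. The $\lambda_m^\pm$ are all the zeros of $\Delta^2-4$, counted with multiplicity. The derivative $\Delta'$ has one simple zero $\lambda_m^*$ in each gap and no others.

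(Z2) Put $v=\operatorname{arccosh}(|\Delta|/2)$ on the gaps, $v=0$ elsewhere, and $d\nu=\pi^{-1}v\,dk$. Then
\[
p(\lambda)=\pi\lambda-\int\frac{d\nu(k)}{\lambda-k}
\]
satisfies $\Delta=2\cos p$, and $p(k\pm i0)=\pi m\pm iv(k)$ on $G_m$. Moreover, $\nu(\R)=g\|u\|_{L^2}^2$ and $\int k^2d\nu=g\cE(u)$.

(Z3) There is a real analytic diffeomorphism $u\mapsto(z_m(u))_{m\in\Z}$ of $L^2$ onto $\ell^2$, and of $H^1$ onto the corresponding weighted space, such that $|z_m|^2=I_m:=\nu(G_m)/g$. It turns Hamiltonian equations $i\dot u=\partial_{\bar u}w$ into $i\dot z=\partial_{\bar z}w$. The functions $\Delta(\lambda;\cdot)$ and $\cE$ depend only on the actions $I_m$.

When no potential is displayed, these objects refer to $\phi_0$.

\begin{definition}
Let $\cO=\{m:I_m>0\}$ index the open gaps. Let $\Lambda$ be the set of integer sequences $\eta$ with finite support in $\cO$ and $\sum\eta_m=0$. For $\theta$ in the compact group $\cT=(\R/2\pi\Z)^{\Z}$, define $\phi_\theta$ by $z_m(\phi_\theta)=e^{-i\theta_m}z_m(\phi_0)$, and put $P(\theta)=|\phi_\theta\ra\la\phi_\theta|$. For $\eta\in\Lambda$ and small $s$, let $u_s$ have the angles of $\phi_0$ and the actions $I+s\eta$.
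\end{definition}

The map $\theta\mapsto\phi_\theta$ is continuous, and it parametrizes the invariant torus of $\phi_0$. We have $\phi(t)=\phi_{t\omega}$, where $\omega_m=\partial\cE/\partial I_m$ for $m\in\cO$. Only the coordinates in $\cO$ matter. Since $\sum I_m=\|u\|_{L^2}^2$ generates the phase rotations,
\begin{equation}\label{eq:inj}
P(\theta)=P(\theta')\iff \theta-\theta'\text{ is constant on }\cO .
\end{equation}
Translations preserve $\Delta$, so $\cO$ has at least two elements unless $\phi_0$ is a plane wave.

On the quantum side we put $c=g/N$ and use the Bethe ansatz \cite{LL,YY,Dor}.

(B1) For all integers $m_1\leqslant\dots\leqslant m_N$, the equations
\begin{equation}\label{eq:Bethe}
\pi k_j=\pi m_j+\sum_{l\neq j}\arctan\frac{c}{k_j-k_l}
\end{equation}
have a unique solution $k_1<\dots<k_N$. The corresponding Bethe vectors form an orthonormal basis of $L_s^2(\T^N)$, consisting of eigenvectors of $H_N$ with eigenvalues $\sum k_j^2$.

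We label the basis vectors $\chi_n$ and their eigenvalues $E(n)$ by the occupation numbers $n_m=\#\{j:m_j=m\}$. A function of $n$ is identified with the operator which it defines in this basis. We write $\Psi_N=\phi_0^{\otimes N}$ and give the labels the probability $\PP(n)=|\la\chi_n,\Psi_N\ra|^2$. Finally, set
\[
\Omega_\eta(n)=E(n+\eta)-E(n)
\]
if $n+\eta$ is a label, and $\Omega_\eta(n)=0$ otherwise.

\subsection{Statement of The Main Theorems}

\begin{theorem}\label{THM:Main}
Let $g>0$, let $\phi_0\in H^1(\T)$ be normalized, and let $\ell\geqslant1$. The following hold as $N\to\infty$.

(i) If $T_N=o(\sqrt N)$, then
\[
\sup_{|t|\leqslant T_N}\Tr\big|\gamma_N^{(\ell)}(t)-|\phi(t)\ra\la\phi(t)|^{\otimes\ell}\big|\to0 .
\]
If $\phi_0$ is not a plane wave, this fails for every other sequence $T_N\geqslant0$.

(ii) There is a centered Gaussian sequence $\xi=(\xi_m)_{m\in\cO}$, depending only on $g$ and $\phi_0$, such that $\eta\cdot\xi$ has positive variance for all $\eta\in\Lambda\setminus\{0\}$, and for every $s_0>0$
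\[
\sup_{|t|\leqslant s_0\sqrt N}\Tr\Big|\gamma_N^{(\ell)}(t)-\EE\,P\Big(t\omega+\frac{t}{\sqrt N}\xi\Big)^{\otimes\ell}\Big|\to0 .
\]

(iii) If $T_N/\sqrt N\to\infty$, then, with $d\theta$ the Haar measure,
\[
\sup_{t_0\in\R}\frac1{T_N}\int_{t_0}^{t_0+T_N}\Tr\Big|\gamma_N^{(\ell)}(t)-\int_{\cT}P(\theta)^{\otimes\ell}d\theta\Big|\,dt\to0 .
\]
\end{theorem}

\begin{remark}
No upper bound on $T_N$ and no nonresonance condition on $\omega$ is needed in (iii). The limit there is the equilibrium state in which all conserved quantities of equation \ref{eq:NLS} are fixed, the classical form of the generalized Gibbs ensemble of \cite{RDYO}. The time average cannot be removed, because the $N$-body evolution is almost periodic.
\end{remark}

Theorem \ref{THM:Main} follows from the next two theorems. Let $A$ be a self-adjoint one-particle operator whose kernel is a trigonometric polynomial. We call
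\begin{equation}\label{eq:test}
A_N=\Big(\frac1N\sum_{j=1}^NA_j\Big)^\ell
\end{equation}
a test observable. We write $a(\theta)=\la\phi_\theta,A\phi_\theta\ra^\ell$ and $\hat a_\eta=\int e^{-i\eta\cdot\theta}a(\theta)d\theta$. By formula \ref{eq:inj}, $\hat a_\eta=0$ unless $\eta\in\Lambda$.

\begin{theorem}\label{THM:Uniform}
For every test observable and every $\varepsilon>0$, there is a finitely supported function $F$ on $\Lambda$ with $F(0)=1$, such that $\sup_\theta|a(\theta)-\sum F(\eta)\hat a_\eta e^{i\eta\cdot\theta}|\leqslant\varepsilon$ and
\[
\limsup_{N\to\infty}\ \sup_{t\in\R}\Big|\la\Psi_N(t),A_N\Psi_N(t)\ra-\sum_\eta F(\eta)\,\hat a_\eta\,\EE e^{it\Omega_\eta}\Big|\leqslant\varepsilon .
\]
\end{theorem}

\begin{theorem}\label{THM:Freq}
There is a Gaussian sequence $\xi$, nondegenerate as in Theorem \ref{THM:Main}, with the following property. If $\hat a_\eta\neq0$ for some test observable, then $\sqrt N(\Omega_\eta-\eta\cdot\omega)$ converges in law to $\eta\cdot\xi$.
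\end{theorem}

The nondegeneracy of $\xi$ comes from a theorem about equation \ref{eq:NLS} alone.

\begin{theorem}\label{THM:Twist}
For every normalized $\phi_0\in H^1(\T)$ and every $\eta\in\Lambda\setminus\{0\}$,
\[
\frac{d^2}{ds^2}\cE(u_s)\Big|_{s=0}<0 .
\]
\end{theorem}

\subsection{Comparison with Earlier Results}

In \cite{Chen,DL,NRS}, the error terms are integrable in time because the density decays. On the circle nothing decays, and Theorem \ref{THM:Main} shows that the mean field approximation is not uniform in time. In \cite{BBM}, the quadratic Hamiltonian of the excitations is independent of time and its flow is bounded. Around a moving condensate, the frequencies vary with the actions and nearby solutions drift apart linearly in time. We therefore do not expand around the trajectory. We show instead that the $n_m$ generate the rotations $\phi_0\mapsto\phi_\theta$, and that all long time behavior is contained in the differences $\Omega_\eta$. The results of \cite{BBM,Chen,NRS} are stronger than ours in that they hold in norm, with a rate, and do not use integrability.

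The picture of Bethe roots accumulating on the gaps of a classical spectral curve is well known in physics. See \cite{Bet,DBDM} for the present model, and \cite{PG,Smi} for Bohr-Sommerfeld rules obtained from transfer matrices. We supply error bounds which are summable over all gaps, and use them to control the dynamics. Lemma \ref{Lemma:Egorov} uses the counting functional of \cite{KP}. Statements like Theorem \ref{THM:Twist} have been studied for KdV near zero \cite{KMMT}. Our proof uses the ratio of the differentials of quasi-energy and quasi-momentum, familiar from Whitham theory \cite{Lev}.

\subsection{Outline of The Paper}

Section \ref{sec:transfer} contains the estimates for the transfer matrix and our key lemma, Lemma \ref{Lemma:Key}. Theorem \ref{THM:Uniform} is proved in Section \ref{sec:angles}. Theorems \ref{THM:Freq} and \ref{THM:Main} are proved in Section \ref{sec:freq}. The classical input, including Theorem \ref{THM:Twist}, is postponed to Section \ref{sec:classical}.

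Constants depend on $g$, $\phi_0$ and the observable at hand, but never on $N$, $n$, $m$ or $t$. We take $N$ large, write $\la\lambda\ra=1+|\lambda|$, and let inner products be antilinear in the first entry.

\section{The Transfer Matrix and The Bohr-Sommerfeld Rule}\label{sec:transfer}

\subsection{Mean Field Observables}

Let $\cS$ be the symmetrizing projection. For a bounded operator $B$ on $L^2(\T^r)$, put $\Op(B)=\cS(B\otimes1)\cS$ on $L_s^2(\T^N)$. For $r=1$ we write $d\Gamma(B)=N\Op(B)$. A \emph{mean field observable} is a sum
\[
W=\sum_{r=0}^N\varrho_{N,r}\Op(B_r),\qquad \varrho_{N,r}=\prod_{j<r}\Big(1-\frac jN\Big),
\]
where the $B_r$ do not depend on $N$ and $\sum r^j\|B_r\|<\infty$ for all $j$. Its symbol is $w(u)=\sum_r\la u^{\otimes r},B_ru^{\otimes r}\ra$. Let $\{w,a\}$ be the derivative of $a$ along $\dot u=-i\partial_{\bar u}w$, extended linearly to complex $w$.

\begin{lemma}\label{Lemma:MF}
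Let $\|u\|_{L^2}=1$, and let $\beta$ be the component of $\partial_{\bar u}w(u)$ orthogonal to $u$.

(a) We have $\|\beta\|\leqslant\sum r\|B_ru^{\otimes r}\|$ and
\[
\|(W-w(u))u^{\otimes N}\|\leqslant N^{-1/2}\|\beta\|+CN^{-1}\sum r^3\|B_ru^{\otimes r}\| .
\]

(b) If the $B_r$ are self-adjoint, the law of $\sqrt N(W-w(u))$ in the state $u^{\otimes N}$ tends to the centered Gaussian with variance $\|\beta\|^2$.

(c) For a bounded self-adjoint one-particle operator $A$, $i[W,d\Gamma(A)]$ is a mean field observable with symbol $\{w,\la u,Au\ra\}$.

(d) If $\|\Phi_N\|\to1$ and the one-particle density matrix of $\Phi_N$ tends to $|u\ra\la u|$, then $\|(W-w(u))\Phi_N\|\to0$.
\end{lemma}

\begin{proof}
(a) Split $B_ru^{\otimes r}$ according to whether zero, one, or at least two factors are orthogonal to $u$. Since $1-\varrho_{N,r}\leqslant r^2/N$, the first two parts contribute $w(u)u^{\otimes N}+\cS(\beta\otimes u^{\otimes(N-1)})$ up to the stated error. The last summand has norm $N^{-1/2}\|\beta\|$. If $f$ is the third part, then $f\otimes u^{\otimes(N-r)}$ is orthogonal to its image under a permutation $\sigma$ unless $\sigma\{1,\dots,r\}$ meets $\{1,\dots,r\}$ in at least two points. The proportion of such $\sigma$ is at most $r^4/N^2$.

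(b) This is a central limit theorem for quantum U-statistics \cite{GB}. Let $h=|\beta\ra\la u|+|u\ra\la\beta|$ and $W'=W-w(u)-\Op(h)$. On the unit sphere, the symbol of $W'$ vanishes to second order at $u$. By (a), $\|W'(e^{ish/\sqrt N}u)^{\otimes N}\|\leqslant C/N$ for bounded $s$. Duhamel's formula thus allows us to replace $\sqrt N(W-w(u))$ by $N^{-1/2}d\Gamma(h)$ in the characteristic function. The latter is a normalized sum of independent variables of variance $\|\beta\|^2$.

(c) We have $[\Op(B_r),d\Gamma(A)]=\Op([B_r,A_1+\dots+A_r])$.

(d) All density matrices $\gamma^{(j)}$ of $\Phi_N$ tend to $|u\ra\la u|^{\otimes j}$. For $B'=B_r-\la u^{\otimes r},B_ru^{\otimes r}\ra$, we have $\|\Op(B')\Phi_N\|^2=\Tr\,(B'^*\otimes B')\gamma^{(2r)}+O(1/N)\to0$. Now sum over $r$.
\end{proof}

\subsection{Estimates for The Transfer Matrix}

For $r\geqslant1$, let $T_r(\lambda)$ be the operator on $L^2([0,2\pi]^r)$ with kernel
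\[
e^{i\lambda\sum(x_j-y_j)}\big(e^{-i\pi\lambda}1_{x_1>y_1>\dots>x_r>y_r}+e^{i\pi\lambda}1_{y_1>x_1>\dots>y_r>x_r}\big).
\]
Its Hilbert-Schmidt norm is at most $C^re^{\pi|\im\lambda|}/\sqrt{(2r)!}$. The transfer matrix $\tm(\lambda)$ is the mean field observable with $B_0=2\cos\pi\lambda$ and $B_r=g^rT_r(\lambda)$. By Picard iteration, its symbol is $\Delta(\lambda;u)$. In other words, $\tm$ is the normal ordered trace of the monodromy matrix. We use the following result of the quantum inverse scattering method \cite{Skl,Gut,KBI}.

(B2) We have $\tm(\lambda)\chi_n=\tau_n(\lambda)\chi_n$, where $\tau_n$ is the entire function
\begin{equation}\label{eq:tau}
\tau_n(\lambda)=e^{-i\pi\lambda}\prod_j\Big(1+\frac{ic}{\lambda-k_j}\Big)+e^{i\pi\lambda}\prod_j\Big(1-\frac{ic}{\lambda-k_j}\Big).
\end{equation}

Write $\|\Phi\|_*=\max_j\|(1-\partial_{x_j}^2)^{1/2}\Phi\|$.

\begin{lemma}\label{Lemma:Kernel}
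Let $|\im\lambda|\leqslant2$. Then $\|\partial_{\bar u}\Delta(\lambda;\phi_0)\|\leqslant C\la\lambda\ra^{-1}$ and
\begin{equation}\label{eq:var}
\EE|\tau_n(\lambda)-\Delta(\lambda)|^2\leqslant CN^{-1}\la\lambda\ra^{-2}.
\end{equation}
If the kernel of $A$ is a trigonometric polynomial, then
\begin{equation}\label{eq:comm}
|\la\Phi,[\tm(\lambda),d\Gamma(A)]\Phi'\ra|\leqslant C\la\lambda\ra^{-2}\|\Phi\|_*\|\Phi'\|_* .
\end{equation}
For normalized $u,u'$ in a bounded subset of $H^1$,
\begin{equation}\label{eq:lip}
|\Delta(\lambda;u)-\Delta(\lambda;u')|\leqslant C\la\lambda\ra^{-2}\|u-u'\|_{H^1}.
\end{equation}
\end{lemma}

\begin{proof}
An integration by parts gives, for every interval $J\subset[0,2\pi]$,
\begin{equation}\label{eq:ibp}
\Big|\int_Je^{\pm i\lambda y}f(y)dy\Big|\leqslant C\la\lambda\ra^{-1}\|f\|_{H^1}.
\end{equation}
In $T_r\phi_0^{\otimes r}$, the $y$ integrations factor into $r$ such integrals, and the $x_j$ are ordered. Hence $\|T_r\phi_0^{\otimes r}\|\leqslant C^r\la\lambda\ra^{-1}/\sqrt{r!}$. Lemma \ref{Lemma:MF}(a) yields the first two claims.

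Let $r\geqslant2$. In $\la\Phi,(T_r\otimes1)\Phi'\ra$, apply estimate \ref{eq:ibp} to the largest and the smallest variable of each simplex. One of these is an $x$ and the other a $y$, and they are not adjacent. Cauchy-Schwarz in the other $2r-2$ ordered variables gives
\begin{equation}\label{eq:form}
|\la\Phi,(T_r\otimes1)\Phi'\ra|\leqslant\frac{C^r}{\sqrt{(2r-2)!}}\la\lambda\ra^{-2}\|\Phi\|_*\|\Phi'\|_* ,
\end{equation}
whether or not $\Phi,\Phi'$ are symmetric. The operator $T_1$ is the Fourier multiplier $2\sin(\pi\lambda)/(\lambda-m)$. Subtracting the constant $2\lambda^{-1}\sin\pi\lambda$ leaves a multiplier bounded by $C\la m\ra^2\la\lambda\ra^{-2}$, which obeys estimate \ref{eq:form}. The constant drops out of both remaining claims. They follow by summing over $r$, since $A$ is bounded on $H^1$.
\end{proof}

\subsection{The Location of The Bethe Roots}

Fix $0<d\leqslant1/10$ such that the gaps of $\phi_0$ are at least $10d$ apart, and put
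\[
D_m=\{\operatorname{dist}(\lambda,G_m)<2d\},\quad \Gamma_m=\partial D_m,\quad \Sigma=\{|\im\lambda|\leqslant1\}\setminus\bigcup_mD_m .
\]
The set $\Sigma$ is connected. By (Z1), $|\sin p|$ is bounded above and away from zero on $\Sigma$. So there is $\rho>0$ such that, for each $\lambda\in\Sigma$, $\arccos(z/2)$ has a holomorphic branch $F_\lambda$ in $|z-\Delta(\lambda)|<\rho$ with $F_\lambda(\Delta(\lambda))=p(\lambda)$. We take $\rho$ so small that $F_\lambda-p(\lambda)$ is uniformly small. At $z=\Delta(\lambda)$,
\begin{equation}\label{eq:F}
F_\lambda'=-\frac1{2\sin p},\qquad F_\lambda''=-\frac{\cot p}{4-\Delta^2}.
\end{equation}

For a label $n$, let $\nu_n=c\sum\delta_{k_j}$, $S_n(\lambda)=\int(\lambda-k)^{-1}d\nu_n$ and $p_n=\pi\lambda-S_n$. Call $n$ \emph{good} if
\begin{equation}\label{eq:good}
\sup_{|\im\lambda|\leqslant1}|\tau_n-\Delta|\leqslant N^{-2/5}\qquad\text{and}\qquad E(n)\leqslant N(\cE(\phi_0)+1).
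\end{equation}

\begin{lemma}\label{Lemma:Roots}
The probability that $n$ is good tends to one. For good $n$, we have $\operatorname{dist}(k_j,G_{m_j})\leqslant d$ for all $j$, and $|p_n-p|\leqslant CN^{-2/5}$ on $\Sigma$.
\end{lemma}

\begin{proof}
By the mean value inequality and estimate \ref{eq:var},
\[
\EE\sup_{|\im\lambda|\leqslant1}|\tau_n-\Delta|^2\leqslant C/N .
\]
So the first condition in \ref{eq:good} holds with probability tending to one. Assume it. For real $\lambda$,
\[
\tau_n(\lambda)=2\cos Z(\lambda)\prod_l\Big(1+\frac{c^2}{(\lambda-k_l)^2}\Big)^{1/2},\qquad Z(\lambda)=\pi\lambda-\sum_l\arctan\frac c{\lambda-k_l}.
\]
Every term of $Z$ increases between consecutive roots. Equation \ref{eq:Bethe} therefore gives, for $k_j<\lambda<k_{j+1}$,
\begin{equation}\label{eq:Z}
\pi m_j-\arctan\frac c{\lambda-k_j}\leqslant Z(\lambda)\leqslant\pi m_{j+1}+\arctan\frac c{k_{j+1}-\lambda},
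\end{equation}
with one-sided versions for $\lambda<k_1$ and $\lambda>k_N$. The first inequality becomes an equality as $\lambda\downarrow k_j$. For $\lambda$ slightly larger than $k_j$, it follows that $|\cos Z|\geqslant(1+c^2/(\lambda-k_j)^2)^{-1/2}$. Hence $|\tau_n(k_j)|\geqslant2$. On the real points at distance at least $d$ from the gaps, $\sup|\Delta|<2$. So each $k_j$ is within $d$ of some gap.

On $\Sigma$, formula \ref{eq:tau} now gives $\tau_n=2\cos p_n+O(c)$, so $|\cos p_n-\cos p|\leqslant CN^{-2/5}$. Since $p_n-p$ tends to zero at infinity and $|\sin p|$ is bounded below, continuity on $\Sigma$ implies $|p_n-p|\leqslant CN^{-2/5}$.

Take a real $\lambda\in\Sigma$ between $G_m$ and $G_{m+1}$. There $Z=p+o(1)$, and $p$ stays in a fixed compact subset of $(\pi m,\pi m+\pi)$ after translation by $-\pi m$ to $(0,\pi)$. By estimate \ref{eq:Z}, the roots to the left of $\lambda$ have $m_j\leqslant m$ and those to the right have $m_j\geqslant m+1$. Thus $k_j$ is within $d$ of $G_{m_j}$.

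It remains to check the energy condition. The convergence of $p_n$ implies $\nu_n\to\nu$ vaguely. By (Z2), $E(n)/N=g^{-1}\int k^2d\nu_n\geqslant\cE(\phi_0)-o(1)$ with probability tending to one. Also $E(n)\geqslant0$ and $\EE E(n)\leqslant N\cE(\phi_0)$. Markov's inequality finishes the proof.
\end{proof}

The same continuity argument shows that $p(\lambda;u)=F_\lambda(\Delta(\lambda;u))$ on $\Sigma$ when $u$ is normalized and close in $H^1$ to some $\phi_\theta$. Since $I_m=-(2\pi ig)^{-1}\oint_{\Gamma_m}p\,d\lambda$, we obtain the usual formula \cite{GK} for the differential of the action at the points $\phi_\theta$:
\begin{equation}\label{eq:dI}
dI_m=\frac1{4\pi ig}\oint_{\Gamma_m}\frac{d\Delta(\lambda)}{\sin p(\lambda)}\,d\lambda .
\end{equation}

\subsection{The Bohr-Sommerfeld Rule}

For $f$ holomorphic near $\Gamma_m$, put
\[
X_m[f](n)=\frac1{2\pi ic}\oint_{\Gamma_m}fS_n\,d\lambda,\qquad \|f\|=\sup_{\Gamma_m}(|f|+|f'|).
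\]
By Lemma \ref{Lemma:Roots}, $X_m[1](n)=n_m$ for good $n$.

\begin{lemma}[Key Lemma]\label{Lemma:Key}
There are functions $\tilde F_\lambda$, holomorphic and bounded by $C\|f\|$ in $|z-\Delta(\lambda)|<\rho$, such that for all good $n$
\[
X_m[f](n)=\mathrm{const}+\frac1{2\pi i}\oint_{\Gamma_m}\Big(-\frac{f}{c}F_\lambda(\tau_n)+\tilde F_\lambda(\tau_n)\Big)d\lambda+O\Big(\frac{\|f\|}{N\la m\ra^{2}}\Big).
\]
Neither the constant nor $\tilde F_\lambda$ depends on $n$.
\end{lemma}

\begin{proof}
Let $\lambda\in\Gamma_m$. The measure $\nu_n$ has bounded second moment, and its support is at distance at least $d$ from $\lambda$. Separating $|k|\leqslant|\lambda|/2$ from the rest, we find $\int|\lambda-k|^{-2}d\nu_n\leqslant C\la m\ra^{-2}$. Hence
\[
\sum_j\log\Big(1\pm\frac{ic}{\lambda-k_j}\Big)=\pm iS_n-\frac c2S_n'+O(c^2\la m\ra^{-2}),\qquad |S_n'|\leqslant C\la m\ra^{-2}.
\]
So $\tau_n=2\cos p_n-cS_n'\cos p_n+O(c^2\la m\ra^{-2})$. Since $p_n$ is close to $p$, we may apply $F_\lambda$:
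\[
p_n=F_\lambda(\tau_n)-\frac c2S_n'\cot p_n+O(c^2\la m\ra^{-2}).
\]
Insert this in $S_n=\pi\lambda-p_n$, and note that $S_n'\cot p_n=\pi\cot p_n-(\log\sin p_n)'$. An integration by parts gives
\[
\oint_{\Gamma_m}fS_n'\cot p_n\,d\lambda=\mathrm{const}+\oint_{\Gamma_m}\Big(\pi f\cot p_n+f'\log\frac{\sin p_n}{\sin p}\Big)d\lambda .
\]
In the last integral we replace $p_n$ by $F_\lambda(\tau_n)$, at the cost $O(c\la m\ra^{-2}\|f\|)$. This proves the lemma with $2\tilde F_\lambda=\pi f\cot F_\lambda+f'\log(\sin F_\lambda/\sin p)$.
\end{proof}

\section{The Angle Variables / Proof of Theorem \ref{THM:Uniform}}\label{sec:angles}

Let $\Pi$ be the projection onto the span of the good $\chi_n$. It commutes with $H_N$ and $\tm$. We have $\|\Psi_N-\Pi\Psi_N\|\to0$, and $\|\Phi\|_*\leqslant C\|\Phi\|$ on the range of $\Pi$. For $\theta\in\cT$, define the unitary operator
\[
U_\theta=e^{-i\theta\cdot n}.
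\]
Let $J_m=(4\pi ig)^{-1}\oint_{\Gamma_m}\tm(\lambda)\,d\lambda/\sin p(\lambda)$. This is a self-adjoint mean field observable.

\begin{lemma}\label{Lemma:Comm}
(a) If $B=\Pi A_N\Pi$ for a test observable $A_N$, then
\[
\|[\tm(\lambda),B]\|\leqslant CN^{-1}\la\lambda\ra^{-2}\quad(|\im\lambda|\leqslant2),\qquad \|[n_m,B]\|\leqslant C\la m\ra^{-2}.
\]
(b) If $A$ is any bounded one-particle operator, then
\[
\|\Pi[n_m,\Op(A)]\Pi-\Pi[J_m,d\Gamma(A)]\Pi\|\leqslant CN^{-2/5}\|A\| .
\]
\end{lemma}

\begin{proof}
The first bound follows from estimate \ref{eq:comm} and the Leibniz rule, because $\Op(A)$ is bounded for $\|\cdot\|_*$.

Let $X=\Pi(\tm(\lambda)-\Delta(\lambda))$, so that $\|X\|\leqslant N^{-2/5}$. For any $B=\Pi B\Pi$, we have $\|[X^j,B]\|\leqslant j\|X\|^{j-1}\|[\tm(\lambda),B]\|$. Use Lemma \ref{Lemma:Key} with $f=1$, and expand $F_\lambda$ and $\tilde F_\lambda$ in powers of $X$. By formula \ref{eq:F},
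\[
\|[n_m,B]-N[J_m,B]\|\leqslant CN^{3/5}\sup_{\Gamma_m}\|[\tm(\lambda),B]\|+CN^{-1}\la m\ra^{-2}\|B\| .
\]
This gives the second bound in (a). It also gives (b), since $\|[\tm(\lambda),d\Gamma(A)]\|\leqslant C\|A\|$ on $\Gamma_m$.
\end{proof}

The summability in (a) is the point of the lemma. It shows that, uniformly in $N$,
\begin{equation}\label{eq:equi}
\|U_\theta^*BU_\theta-U_{\theta'}^*BU_{\theta'}\|\leqslant C\sum_m\la m\ra^{-2}\operatorname{dist}(\theta_m-\theta_m',2\pi\Z).
\end{equation}

\begin{lemma}\label{Lemma:Egorov}
For each $\theta\in\cT$, the one-particle density matrix of $U_\theta\Pi\Psi_N$ tends to $P(\theta)$ in trace norm.
\end{lemma}

\begin{proof}
The kinetic energy per particle is bounded, so it suffices to check convergence against test observables with $\ell=1$. By estimate \ref{eq:equi} and the continuity of $P$, we may assume that $\theta$ is a finitely supported real sequence.

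Let $j$ be the symbol of $J=\sum\theta_mJ_m$. The vector field $Y=-i\partial_{\bar u}j$ is Lipschitz on the unit sphere of $L^2$. It commutes with phase rotations and satisfies $\re\la u,Y(u)\ra=0$. By formula \ref{eq:dI}, $u(s)=\phi_{s\theta}$ solves $\dot u=Y(u)$. Put $\Phi_N(s)=U_{s\theta}\Pi\Psi_N$ and
\[
\alpha_N(s)=\la\Phi_N(s),\Op(1-P(s\theta))\Phi_N(s)\ra .
\]
By Lemmas \ref{Lemma:Comm}(b) and \ref{Lemma:MF}(c), $\alpha_N'(s)$ equals, up to $o(1)$, the expectation in $\Phi_N(s)$ of a mean field observable with symbol
\[
b(u')=-2\re\Big[\overline{\la u,u'\ra}\,\big(\la Y(u),u'\ra+\la u,Y(u')\ra\big)\Big],\qquad u=u(s).
\]
For normalized $u'$, choose the phase so that $\la u,u'\ra\geqslant0$. Then
\[
|b(u')|\leqslant2|\re\la u'-u,Y(u')-Y(u)\ra|\leqslant C\|u'-u\|^2\leqslant2C(1-|\la u,u'\ra|^2).
\]
We use the quantum de Finetti theorem \cite{LNR} in the following form. If the kinetic energy per particle is bounded, then along a subsequence all density matrices converge in trace norm to $\int|u'\ra\la u'|^{\otimes r}d\mu(u')$, for one probability measure $\mu$ on the unit sphere. It yields $\limsup\alpha_N'(s)\leqslant C\limsup\alpha_N(s)$ for each $s$. The $\alpha_N'$ are uniformly bounded and $\alpha_N(0)\to0$. Fatou's lemma and Gronwall's inequality give $\alpha_N(1)\to0$.
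\end{proof}

\subsection{The Proof of Theorem \ref{THM:Uniform}}

Let $B=\Pi A_N\Pi$ and
\[
B_\eta=\int_\cT e^{-i\eta\cdot\theta}U_\theta^*BU_\theta\,d\theta .
\]
Then $B_\eta\chi_n$ is a multiple of $\chi_{n+\eta}$, and it vanishes unless both $n$ and $n+\eta$ are good labels. Also $B_\eta^*=B_{-\eta}$. By Lemmas \ref{Lemma:Egorov} and \ref{Lemma:MF}(d), $\|(U_\theta^*BU_\theta-a(\theta))\Psi_N\|\to0$ for every $\theta$. Dominated convergence gives
\begin{equation}\label{eq:Beta}
\|(B_\eta-\hat a_\eta)\Psi_N\|\to0 .
\end{equation}

Let $F(\eta)$ be the Fourier coefficients of a Fej\'er kernel in the variables $\theta_{-M},\dots,\theta_M$. If $M$ and the order of the kernel are large, then the Fej\'er sum of $a$ is within $\varepsilon$ of $a$. By estimate \ref{eq:equi}, we also have $\|B-\sum F(\eta)B_\eta\|\leqslant\varepsilon$ for all large $N$. Now $e^{itH_N}B_\eta e^{-itH_N}=B_\eta e^{it\Omega_\eta}$. Hence, uniformly in $t\in\R$,
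\[
\Big|\la\Psi_N(t),A_N\Psi_N(t)\ra-\sum_\eta F(\eta)\la B_{-\eta}\Psi_N,e^{it\Omega_\eta}\Psi_N\ra\Big|\leqslant\varepsilon+o(1).
\]
By formula \ref{eq:Beta}, the inner product in the sum is $\hat a_\eta\EE e^{it\Omega_\eta}+o(1)$, again uniformly in $t$. This proves Theorem \ref{THM:Uniform}.

\section{The Bohr Frequencies / Proofs of Theorems \ref{THM:Freq} and \ref{THM:Main}}\label{sec:freq}

For $\eta\in\Lambda$, let
\[
\psi_\eta(\lambda)=\frac d{ds}\Delta(\lambda;u_s)\Big|_{s=0}=\sum_m\eta_m\frac{\partial\Delta(\lambda)}{\partial I_m}.
\]
By estimate \ref{eq:lip}, $|\psi_\eta|\leqslant C\la\lambda\ra^{-2}$ for $|\im\lambda|\leqslant2$. The following proposition is proved in Section \ref{sec:classical}.

\begin{proposition}\label{Prop:q}
There are real numbers $\tilde\omega_m$ and a function $q$, holomorphic outside the open gaps and satisfying $q(\bar\lambda)=\overline{q(\lambda)}$, with the following properties.

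(a) $q-\lambda^2=O(\log M)$ on the circles $|\lambda|=M+\frac12$, for large integers $M$, and $|q-\tilde\omega_m|+|q'|\leqslant C\la m\ra$ on $\Gamma_m$.

(b) $(q-\tilde\omega_m)/\sin p$ extends holomorphically to $D_m$.

(c) Define the bilinear form
\[
\cQ(\alpha,\beta)=\frac1{2\pi ig}\sum_m\oint_{\Gamma_m}(q-\tilde\omega_m)\cot p\,\frac{\alpha\beta}{4-\Delta^2}\,d\lambda .
\]
For $\eta\in\Lambda\setminus\{0\}$, we have $\eta\cdot\tilde\omega=\eta\cdot\omega$ and
\[
\frac{d^2}{ds^2}\cE(u_s)\Big|_{s=0}=\cQ(\psi_\eta,\psi_\eta)<0 .
\]
\end{proposition}

Let $\cQ_M$ be the part of $\cQ$ with $|m|\leqslant M$, and put $\|\alpha\|_j^2=\sum_m\la m\ra^{2j}\oint_{\Gamma_m}|\alpha|^2|d\lambda|$. By (a),
\begin{equation}\label{eq:Qbound}
|\cQ_M(\alpha,\beta)|\leqslant C\|\alpha\|_0\|\beta\|_1 .
\end{equation}

We record a consequence of (a) alone. Let $\mu$ be a positive measure of mass $g$, with bounded second moment, supported within distance $d$ of the gaps. On the circles in (a), its Stieltjes transform is $S_\mu=g/\lambda+O(\lambda^{-2})$. Write $q-\tilde\omega_m=(\lambda^2-\tilde\omega_m)+(q-\lambda^2)$, and for the second summand deform the contours to the circle. We get
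\begin{equation}\label{eq:sum}
\sum_{|m|\leqslant M}\frac1{2\pi i}\oint_{\Gamma_m}(q-\tilde\omega_m)S_\mu\,d\lambda=\sum_{|m|\leqslant M}\int_{D_m}(k^2-\tilde\omega_m)d\mu+C_M+O\Big(\frac{\log M}M\Big),
\end{equation}
where $C_M$ does not depend on $\mu$.

\subsection{The Proof of Theorem \ref{THM:Freq}}

Fix $\eta\neq0$ and a test observable with $\hat a_\eta\neq0$. Put
\[
\zeta_n=\sqrt N(\tau_n-\Delta),\qquad \delta_n=N(\tau_{n+\eta}-\tau_n).
\]

Step I: Linearization of $\Omega_\eta$. The roots of a good label are $O(\sqrt N)$. Formula \ref{eq:sum} with $\mu=\nu_n$ and $M=N^2$ gives
\[
E(n)-\tilde\omega\cdot n=\mathrm{const}+\sum_{|m|\leqslant N^2}X_m[q-\tilde\omega_m](n)+O(N^{-1}\log N).
\]
Suppose that $n$ and $n+\eta$ are both good, and apply Lemma \ref{Lemma:Key} to each. Its errors add up to $O(N^{-1}\log N)$. By formula \ref{eq:F} and Taylor's theorem,
\[
-\frac{F_\lambda(\tau_{n+\eta})-F_\lambda(\tau_n)}c=\frac{\delta_n}g\Big[\frac1{2\sin p}+\frac{\cot p}{4-\Delta^2}\Big(\frac{\zeta_n}{\sqrt N}+\frac{\delta_n}{2N}\Big)+O(N^{-4/5})\Big].
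\]
The function $\delta_n$ is entire. By Proposition \ref{Prop:q}(b), the first term in the bracket contributes zero after multiplication by $q-\tilde\omega_m$ and integration. The terms $\tilde F_\lambda$ contribute $O(N^{-1}\la m\ra|\delta_n|)$ to the integrand. Thus
\begin{align}\label{eq:lin}
\sqrt N(\Omega_\eta-\eta\cdot\omega)={}&\cQ_{N^2}(\zeta_n,\delta_n)+O\big(N^{-1/2}(\|\delta_n\|_1^2+\log N)\big)\\
&+O\Big(N^{-3/10}\sum_{|m|\leqslant N^2}\la m\ra\oint_{\Gamma_m}|\delta_n||d\lambda|\Big).\notag
\end{align}

Step II: The limit of $\delta_n$. Consider the measure $\PP'(n)=|\la\chi_n,B_{-\eta}\Psi_N\ra|^2$. It is carried by the labels for which $n$ and $n+\eta$ are good. By formula \ref{eq:Beta}, $\PP'-|\hat a_\eta|^2\PP$ tends to zero in total variation. We have the operator identity
\[
\delta_n(\lambda)B_{-\eta}=-N[\tm(\lambda),B_{-\eta}]=-\int e^{i\eta\cdot\theta}U_\theta^*\Pi\,N[\tm(\lambda),A_N]\,\Pi U_\theta\,d\theta .
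\]
By Lemma \ref{Lemma:Comm}(a), $\EE'|\delta_n(\lambda)|^2\leqslant C\la\lambda\ra^{-4}$. So the errors in formula \ref{eq:lin} tend to zero in $\PP'$-mean.

By the Leibniz rule and Lemmas \ref{Lemma:MF}(c), \ref{Lemma:MF}(d) and \ref{Lemma:Egorov}, the operator $iN[\tm(\lambda),A_N]$ acts on $U_\theta\Pi\Psi_N$, up to $o(1)$, as multiplication by
\[
\{\Delta(\lambda;u),\la u,Au\ra^\ell\}(\phi_\theta)=\sum_{m\in\cO}\frac{\partial\Delta(\lambda)}{\partial I_m}\frac{\partial a}{\partial\theta_m}(\theta).
\]
By (Z3), this series is a pairing of two gradients bounded in $\ell^2$, so it may be integrated term by term. Its Fourier coefficient at $-\eta$ is $-i\psi_\eta\hat a_{-\eta}$. Hence
\[
\delta_n(\lambda)B_{-\eta}\Psi_N=\psi_\eta(\lambda)\hat a_{-\eta}\Psi_N+o(1)=\psi_\eta(\lambda)B_{-\eta}\Psi_N+o(1).
\]
By dominated convergence, $\EE'\|\delta_n-\psi_\eta\|_1^2\to0$. Estimate \ref{eq:var} shows that $\EE\|\zeta_n\|_0^2\leqslant C$. Together with estimate \ref{eq:Qbound} and $\hat a_\eta\neq0$, this proves that
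\[
\sqrt N(\Omega_\eta-\eta\cdot\omega)-\cQ(\zeta_n,\psi_\eta)\to0\quad\text{in $\PP$-probability}.
\]

Step III: The Gaussian limit. For fixed $M$, $\cQ_M(\tm-\Delta,\psi_\eta)$ is a self-adjoint mean field observable. Its symbol $y_M(u)=\cQ_M(\Delta(\cdot;u)-\Delta,\psi_\eta)$ vanishes at $\phi_0$. Let $\beta_{\eta,M}$ be the component of $\partial_{\bar u}y_M(\phi_0)$ orthogonal to $\phi_0$. By Lemma \ref{Lemma:MF}(b), $\cQ_M(\zeta_n,\psi_\eta)$ converges in law to a centered Gaussian with variance $\|\beta_{\eta,M}\|^2$. Lemma \ref{Lemma:Kernel} shows that
\[
\EE|(\cQ-\cQ_M)(\zeta_n,\psi_\eta)|\leqslant C/M,
\]
and that $\beta_{\eta,M}$ has a limit $\beta_\eta$ in $L^2$. So $\cQ(\zeta_n,\psi_\eta)$ converges in law to a centered Gaussian with variance $\|\beta_\eta\|^2$.

The vector $\beta_\eta$ is defined for every $\eta\in\Lambda$ and is additive in $\eta$. Hence there is a centered Gaussian sequence $\xi$ with $\EE(\eta\cdot\xi)^2=\|\beta_\eta\|^2$ on $\Lambda$. Finally, differentiate $y_M$ along the curve $u_s$, which lies on the unit sphere, and let $M\to\infty$:
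\[
2\re\la\beta_\eta,\partial_su_s|_{s=0}\ra=\cQ(\psi_\eta,\psi_\eta).
\]
By Proposition \ref{Prop:q}(c), $\beta_\eta\neq0$ for $\eta\neq0$. This proves Theorem \ref{THM:Freq}.

\subsection{The Proof of Theorem \ref{THM:Main}}

The expectation of $A_N$ is $\Tr A^{\otimes\ell}\gamma_N^{(\ell)}+O(1/N)$. The operators $A^{\otimes\ell}$ span the permutation invariant operators with trigonometric polynomial kernels. All density matrices in Theorem \ref{THM:Main} have uniformly bounded kinetic energy, so a cutoff to frequencies below $M$ changes them by $O(1/M)$ in trace norm. It therefore suffices to prove each convergence for a fixed test observable.

By Theorem \ref{THM:Freq}, if $\hat a_\eta\neq0$, then
\[
\EE e^{it\Omega_\eta}=\EE e^{i\eta\cdot(t\omega+t\xi/\sqrt N)}+o(1)
\]
uniformly for $|t|\leqslant s_0\sqrt N$. Inserting this in Theorem \ref{THM:Uniform} proves (ii). Since $P$ is uniformly continuous, the first claim of (i) follows.

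Suppose that $\phi_0$ is not a plane wave and that $T_N\geqslant s\sqrt N$ along a subsequence, with $s>0$. Passing to a further subsequence, $s\sqrt N\omega\to\theta$ in $\cT$. If the convergence in (i) held, then (ii) would give $\EE P(\theta+s\xi)=P(\theta)$. A rank one projection is an extreme point of the density matrices, so $P(\theta+s\xi)=P(\theta)$ almost surely. By formula \ref{eq:inj}, $s(\xi_m-\xi_{m'})\in2\pi\Z$ almost surely for all $m,m'\in\cO$. This is impossible, because $\cO$ has two distinct elements and their difference variable is a nondegenerate Gaussian.

For (iii), let $\eta\neq0$ and $\hat a_\eta\neq0$, and let $\Omega_\eta'$ be an independent copy of $\Omega_\eta$. For every $t_0$,
\[
\frac1{T_N}\int_{t_0}^{t_0+T_N}|\EE e^{it\Omega_\eta}|^2dt\leqslant\EE\min\Big(1,\frac2{T_N|\Omega_\eta-\Omega_\eta'|}\Big).
\]
The right side tends to zero, since $\sqrt N(\Omega_\eta-\Omega_\eta')$ has a nondegenerate Gaussian limit and $T_N/\sqrt N\to\infty$. In Theorem \ref{THM:Uniform}, only the term $\hat a_0=\int a\,d\theta$ survives. This proves (iii).

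\section{The Frequencies of The Cubic Equation / Proof of Theorem \ref{THM:Twist}}\label{sec:classical}

We prove Proposition \ref{Prop:q}, which contains Theorem \ref{THM:Twist}.

\subsection{Construction of $q$}

We look for $q$ with
\[
q'=Vp',\qquad V(\lambda)=\frac{2\lambda}\pi-\sum_{m\in\cO}\frac{\kappa_m}{\lambda-\lambda_m^*}.
\]
On an open gap, the boundary values of $p'$ are $\pm iv'$, and $v'$ has a simple zero at $\lambda_m^*$. So $Vp'$ has a single valued primitive outside the open gaps if
\begin{equation}\label{eq:period}
\int_{G_j}Vv'\,dk=0\qquad(j\in\cO).
\end{equation}
For $j,m\in\cO$ with $j\neq m$, put
\[
K_{jm}=\frac1\pi\int_{G_j}\frac{v'dk}{k-\lambda_m^*}=\int_{G_j}\frac{d\nu}{(k-\lambda_m^*)^2},\qquad K_m=-\frac1\pi\int_{G_m}\frac{v'dk}{k-\lambda_m^*}.
\]
Then $0<K_{jm}\leqslant C\nu(G_j)$. By (Z2), $p'(\lambda)=\pi+\pi^{-1}\int v'dk/(k-\lambda)$. Letting $\lambda\to\lambda_m^*$, we find
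\[
K_m=\pi+\sum_{j\neq m}K_{jm}\in[\pi,C].
\]
Since $\int_{G_j}kv'dk=-\pi\nu(G_j)$, equation \ref{eq:period} reads
\[
K_j\kappa_j=\frac2\pi\nu(G_j)+\sum_{m\neq j}K_{jm}\kappa_m .
\]
The matrix $(K_{jm}/K_m)_{j\neq m}$ has positive entries and column sums at most $1-\pi/C$. The Neumann series for the unknowns $K_j\kappa_j$ therefore converges in $\ell^1$, and gives a solution with
\begin{equation}\label{eq:kappa}
0<\kappa_j\leqslant C\nu(G_j).
\end{equation}
Let $q$ be a primitive of $Vp'$ which is real between the gaps.

At distance at least $d$ from the gaps, the finite second moment of $\nu$ gives $p'=\pi+O(\la\lambda\ra^{-2})$ and $V=2\lambda/\pi+O(\la\lambda\ra^{-1})$. Hence $q'=2\lambda+O(\la\lambda\ra^{-1})$. This proves the bounds on $q-\lambda^2$ and $q'$ in (a).

On an open gap, the two boundary values of $q'$ add up to zero. So those of $q$ add up to $2\tilde\omega_m$, where $\tilde\omega_m=q(\lambda_m^\pm)$. Both $q-\tilde\omega_m$ and $\sin p$ change sign across the gap. At the endpoints, $\sin p$ vanishes exactly like a square root, and $q-\tilde\omega_m$ at least as fast. Their quotient is thus holomorphic in $D_m$. At a closed gap, $q$ is holomorphic and $\sin p$ has a simple zero, and we put $\tilde\omega_m=q(\lambda_m^*)$. This proves (b).

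By (b), $\oint_{\Gamma_m}(q-\tilde\omega_m)\,d\lambda/\sin p=0$, while $|\oint_{\Gamma_m}d\lambda/\sin p|\to2$ as $|m|\to\infty$. The oscillation of $q$ on $\Gamma_m$ is $O(\la m\ra)$. It follows that $|q-\tilde\omega_m|\leqslant C\la m\ra$ on $\Gamma_m$, which completes (a).

\subsection{The Variation of The Energy}

Subtract formula \ref{eq:sum} for $\nu$ from the same formula for the measure of $u_s$, and let $M\to\infty$. By (Z2),
\[
\cE(u_s)-\cE(\phi_0)-s\,\eta\cdot\tilde\omega=-\frac1{2\pi ig}\sum_m\oint_{\Gamma_m}(q-\tilde\omega_m)\big[F_\lambda(\Delta(\lambda;u_s))-F_\lambda(\Delta(\lambda))\big]d\lambda .
\]
Expand $F_\lambda$ by formula \ref{eq:F}. The linear term integrates to zero by (b). By estimate \ref{eq:lip}, $|\Delta(\lambda;u_s)-\Delta(\lambda)|\leqslant C|s|\la\lambda\ra^{-2}$, so the remaining terms are summable. The right side is therefore $\frac12s^2\cQ(\psi_\eta,\psi_\eta)+o(s^2)$. This identifies both derivatives in (c).

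\subsection{Strict Concavity}

Write $\psi=\psi_\eta$. It is real on $\R$ and $O(\la\lambda\ra^{-2})$ there, and $|\psi|\leqslant Ce^{\pi|\im\lambda|}$ everywhere. By Phragm\'en-Lindel\"of, $|\psi|\leqslant C\la\lambda\ra^{-2}e^{\pi|\im\lambda|}$. On the circles $|\lambda|=M+\frac12$ we have $p=\pi\lambda+o(1)$, and hence
\begin{equation}\label{eq:decay}
\psi/\sin p=O(M^{-2}).
\end{equation}
Formula \ref{eq:dI} says that
\begin{equation}\label{eq:periods}
\frac1{4\pi ig}\oint_{\Gamma_m}\frac{\psi}{\sin p}\,d\lambda=\eta_m .
\end{equation}
In particular, $\psi$ vanishes at every closed gap. The meromorphic function $R=\psi^2/(4-\Delta^2)$ thus has at most simple poles, located at the endpoints of the open gaps.

The function $(q-\tilde\omega_m)\cot p$ is holomorphic in $D_m$. At an endpoint of an open gap, its value is $\lim q'/p'=V$. So $g\cQ(\psi,\psi)$ is the sum of the residues of $VR$ at these endpoints. By estimate \ref{eq:decay}, $VR=O(M^{-3})$ on the circles, so the sum of all its residues is zero. Its other poles are at the points $\lambda_m^*$, $m\in\cO$. We arrive at
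\[
g\,\cQ(\psi,\psi)=-\sum_{m\in\cO}\kappa_m\frac{\psi(\lambda_m^*)^2}{\Delta(\lambda_m^*)^2-4}.
\]
By estimate \ref{eq:kappa} and $|\Delta(\lambda_m^*)|>2$, this is nonpositive.

If it were zero, $\psi$ would vanish at all the zeros of $\Delta'$. Then $\psi/\Delta'=-\psi/(2p'\sin p)$ would be entire and $O(M^{-2})$ on the circles. This forces $\psi=0$, and then $\eta=0$ by formula \ref{eq:periods}. The proofs of Proposition \ref{Prop:q} and Theorem \ref{THM:Twist} are complete.

\end{document}
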